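\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathfrak d}
\newcommand{\G}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dmax}{d_n^{\max}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Asymptotic expansion of the maximal dimension]{Asymptotic expansion of the maximal dimension of irreducible representations of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest dimension $\dmax$ of an irreducible representation of the symmetric group $S_n$ determines the probability of the most likely Robinson--Schensted shape of a random permutation. We prove that
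\[
\log\frac{\dmax}{\sqrt{n!}}=-\dd\sqrt n+\frac{(\log n)^4}{1536\,\pi^4}+o\big((\log n)^4\big),
\]
where $\dd=0.70034\cdots$ is given by an elementary series. The existence of the leading constant was a question of Vershik and Kerov, recently settled by Aggarwal and Elboim. We write the logarithm of the hook product as a quadratic form and compare it with its average over the lattice roundings of the limit shape, which yields $\dd$. The second term is the gain from flattening the limit shape at its rational slopes. It is evaluated as a Dirichlet integral of the generating function of the divisor function. As a consequence, the maximal diagrams stay within $O((\log n)^{5/2})$ boxes of the limit shape and are locally roundings of it.
\end{abstract}
\keywords{Plancherel measure, maximal dimension, asymptotics, lattice points, divisor function}
\subjclass[2010]{05A16, 05E10, 20C30, 11P21}
\maketitle

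\section{Introduction}

Let $d_\lambda$ be the number of standard Young tableaux of shape $\lambda\vdash n$, that is, the dimension of the corresponding irreducible representation of $S_n$. The Robinson--Schensted shape of a uniform random permutation equals $\lambda$ with the Plancherel probability $d_\lambda^2/n!$, and summing these weights over $\lambda_1\le l$ gives the distribution of the length of longest increasing subsequences. This paper is about the largest single weight, or equivalently about
\[
\dmax:=\max_{\lambda\vdash n}d_\lambda\qquad(n\to\infty).
\]

\subsection*{Prior work}

\subsubsection*{The maximal dimension and Ulam's problem}
The question of the size of $\dmax$ goes back to the 1954 character computations of Bivins, Metropolis, Stein and Wells \cite{BMSW}. Baer and Brock \cite{BB} studied it numerically together with Ulam's problem on increasing subsequences, and the tables were extended by McKay \cite{Mc} and by Vershik and Pavlov \cite{VP}. In 1977, Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK77} found the limit shape of the diagrams of large dimension by minimizing a continuous hook integral.

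\subsubsection*{The Vershik--Kerov problem}
In 1985, Vershik and Kerov \cite{VK85} showed that
\begin{equation}\label{eq:VK}
0.11<\frac1{\sqrt n}\log\frac{\sqrt{n!}}{\dmax}<1.29
\end{equation}
for large $n$, and asked whether this quantity converges. The analogous question for Plancherel-typical diagrams was answered by Bufetov \cite{Bu}. The existence of the limit in \eqref{eq:VK} was proved in 2026 by Aggarwal and Elboim \cite{AE}. We are not aware of an earlier closed formula for it, or of a determination of the order of the remainder.

\subsubsection*{Expansions}
For sums of Plancherel weights much finer results are available. Baik, Deift and Johansson \cite{BDJ} obtained the limit law of $\lambda_1$, and Bornemann \cite{Bo} expanded it in powers of $n^{-1/3}$ with explicit coefficients, under a hypothesis on the zeros of the generating functions. Both works start from determinantal formulae for the Poissonized sums. No such formula is known for the maximum, and its finite-size correction turns out to be of a different kind.

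\subsection*{The new findings}
Our main result, Thm.~\ref{thm:main}, is the expansion
\begin{equation}\label{eq:main}
\dmax=\sqrt{n!}\,\exp\Big(-\dd\sqrt n+\frac{(\log n)^4}{1536\,\pi^4}+o\big((\log n)^4\big)\Big)
\end{equation}
with the constant\footnote{The second term in \eqref{eq:main} stays below $1$ for $n\le 10^8$, so it cannot be detected in the existing tables.}
\begin{equation}\label{eq:d}
\dd=\frac4{\pi^2}\bigg(\log\pi+\sum_{m=2}^\infty m^2\Big(1-\frac{\pi}{2m}\cot\frac{\pi}{2m}\Big)\log\frac{m^2}{m^2-1}\bigg)=0.70034\cdots.
\end{equation}
The proof is unconditional and does not use \cite{AE}. It also describes the maximal diagrams, see Cor.~\ref{cor:shape}.

The first term is the average cost of rounding the limit shape to a lattice path. As a function of the local slope, this cost has a cusp at every rational number. It therefore pays to flatten the curve slightly, before rounding it, wherever its slope is a fraction $p/q$ with $q\le n^{1/6}$. Each such fraction contributes a gain of order $q^{-2}\log^3(n^{1/6}/q)$, and these gains add up to the second term. Most of the work goes into showing that no diagram does better.

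Several ingredients have well-known models. The quadratic form of Sect.~\ref{sect:hook} is a lattice version of the hook integral \cite{LS,VK85}, cf.\ also \cite{NO}. That rounded straight lines are the ground states of homogeneous convex lattice gases is due to Hubbard \cite{Hu} and to Pokrovsky and Uimin \cite{PU}; for the locking at rational densities see \cite{BaBr}. Rounding with one random threshold is the device behind Lov\'asz's extension \cite{Lo}. The dissection in Sect.~\ref{sect:blocks} follows the tradition of lattice point problems for convex curves, cf.\ \cite{BL}. The series of Sect.~\ref{sect:flux} were studied by Wigert \cite{Wi} and Wilton \cite{Wt}.

\subsection*{Organization of the paper}

\subsubsection*{Part I: Preparatory Results}
Sect.~\ref{sect:hook} reduces the problem to the minimization of a quadratic form. Sect.~\ref{sect:blocks} cuts the limit shape into arcs on which it is equidistributed modulo one. The two terms of \eqref{eq:main} are computed in Sects.~\ref{sect:lead} and~\ref{sect:flux}.

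\subsubsection*{Part II: The Maximal Dimension}
Sect.~\ref{sect:main} proves matching upper and lower bounds, and Sect.~\ref{sect:shape} treats the maximal diagrams. A classical estimate is proved in Appendix~\ref{app}.

\subsubsection*{Notation}
Throughout, $n$ is large and
\[
\theta:=\sqrt n,\qquad L:=\log\theta,\qquad \G:=\frac{L^4}{96\,\pi^4}=\frac{(\log n)^4}{1536\,\pi^4}.
\]
We write $e(x)=e^{2\pi ix}$, $\nabla_mf(x)=f(x+m)-f(x)$, and
\[
\psi(x):=\tfrac12-\{x\},\qquad B(x):=\{x\}(1-\{x\}),\qquad\text{so that } B'=2\psi .
\]
The mean of $f$ over the integers in a set $A$ is $\bar f_A$. The constants implied by $O$, $\lesssim$, $\asymp$ are absolute unless stated otherwise.

\part*{Part I: Preparatory Results}

\section{The Hook Product as a Quadratic Form}\label{sect:hook}

Let $h(s)$ be the number of boxes of $\lambda$ of content $s\in\Z$. We call $Y(s):=h(s)+s_+$ the \emph{profile} of $\lambda$. The profiles are exactly the functions $\Z\to\Z$ with increments in $\{0,1\}$ that equal $s_+$ for large $|s|$. In these coordinates the limit shape is the convex function $N$ given by
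\[
\omega(x):=\frac{\mathbf 1_{|x|<2\theta}}{\pi\sqrt{4\theta^2-x^2}},\qquad \alpha(x):=\int_{-\infty}^x\omega,\qquad N(x):=\int_{-\infty}^x\alpha .
\]
The function $g(x):=N(x)-x_+$ vanishes for $|x|\ge2\theta$, and $g''=\omega-\delta_0$, $\int g=\theta^2$. Put $D(x):=\big||x|-2\theta\big|$. For $|x|<2\theta$ we have $x=-2\theta\cos\pi\alpha(x)$ and
\begin{equation}\label{eq:shape}
\begin{gathered}
\omega\asymp(\theta D)^{-1/2},\qquad \min(\alpha,1-\alpha)\asymp D\omega,\qquad g\asymp D^2\omega,\\
|\alpha(t)-\alpha(x)|\lesssim\omega(x)\,|t-x|\qquad(t\in\R).
\end{gathered}
\end{equation}
The deviation of $\lambda$ from the limit shape is the function $f:=Y-N=h-g$ on $\Z$. We measure it by
\[
Q(f):=\frac12\sum_{s<t}J_{t-s}\big(f(t)-f(s)\big)^2,\qquad J_1:=\log\pi,\quad J_m:=\log\frac{m^2}{m^2-1}\quad(m\ge2).
\]
Note that $m^{-2}\le J_m=m^{-2}+O(m^{-4})$.

\begin{lemma}\label{lem:chain}
Let $A$ be an interval of at most $n^2$ integers, and suppose $|f(t)-f(s)|\le a+\sqrt{\gamma(s,t)}$ for all $s<t$ in $A$. Then
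\[
\max_A|f-\bar f_A|\lesssim aL+\Big(L\sum_{s<t\in A}\frac{\gamma(s,t)}{(t-s)^2}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Join a given point to $A$ by $O(L)$ nested intervals $A_i$ whose lengths double, except possibly in the last step. The means over $A_{i-1}$ and $A_i$ differ by $O\big(a+|A_i|^{-1}(\sum_{s<t\in A_i}\gamma)^{1/2}\big)$. Now apply the Cauchy--Schwarz inequality and $\sum_{|A_i|>m}|A_i|^{-2}\lesssim m^{-2}$.
\end{proof}

\begin{theorem}\label{thm:hook}
Let $W(s):=\arcosh(|s|/2\theta)$ for $|s|>2\theta$ and $W(s):=0$ otherwise. Uniformly in $\lambda\vdash n$,
\[
\log\frac{\sqrt{n!}}{d_\lambda}=Q(f)+\langle W,h\rangle+O\big(L+Q(f)/\theta\big).
\]
\end{theorem}
\begin{proof}
Put $\lg(s):=\log|s|$ for $s\ne0$ and $\lg(0):=-\log2\pi$, and let $\Delta$ be the second difference. Then $\Delta\lg(m)=-J_{|m|}$ for $m\ne0$ and $\Delta\lg(0)=2\log 2\pi=2\sum_{m\ge1}J_m$, so that $Q(f)=\frac12\langle f,\Delta\lg*f\rangle$. We claim that the hook product $H_\lambda=|\lambda|!/d_\lambda$ of any partition satisfies
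\begin{equation}\label{eq:hook}
\log H_\lambda=Q(h)+\langle\lg,h\rangle .
\end{equation}
Indeed, $\Delta Y$ equals $1$ at the contents of addable boxes, $-1$ at those of removable boxes, and $0$ elsewhere. Adding a box of content $s$ increases the right side by
\[
(\lg*\Delta Y)(s)+\log2\pi=\sum_{t\ne s}\Delta Y(t)\log|s-t|.
\]
By Kerov's form of the hook formula \cite{Ke}, this is also the increment of $\log H_\lambda$.

Inserting $h=g+f$ into \eqref{eq:hook} gives, with $\varphi:=\lg*\Delta N-L$,
\begin{equation}\label{eq:hook2}
\log H_\lambda-nL=\tfrac12\langle\lg-L,g\rangle+\tfrac12\langle\varphi,g\rangle+\langle\varphi,f\rangle+Q(f).
\end{equation}
Interpolate $\lg$ linearly between the integers and put $\kappa(x):=\lg(x)-\log|x|$. This function is even and $O(x^{-2})$ at infinity, and $\int\kappa=0$ by Stirling's formula. Since $\Delta N$ is the convolution of $\omega$ with the unit tent function, and $\int\log|s-x|\,\omega(x)\,dx=L+W(s)$, we have $\varphi=W+\kappa*\omega$. Moreover,
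\[
|(\kappa*\omega)(s)|\lesssim\theta^{-1/2}(1+D(s))^{-3/2}.
\]
For $D\le2$ this is immediate. Otherwise write the convolution as $\int\kappa(x)(\omega(s-x)-\omega(s))\,dx$. On $|x|\le D/2$ use the evenness of $\kappa$ and $|\omega''|\lesssim\theta^{-1/2}D^{-5/2}$. On $|x|>D/2$ use that an interval of length $r$ has $\omega$-mass $O(\sqrt{r/\theta})$.

By \eqref{eq:shape} it follows that $\langle\varphi,g\rangle=O(1)$ and $\langle\varphi,f\rangle=\langle W,h\rangle+O(\theta^{-1/2}\|f\|_\infty)$. Lemma~\ref{lem:chain}, applied to an interval of $n^2$ integers containing the support of $f$, gives
\begin{equation}\label{eq:sup}
\|f\|_\infty\lesssim1+\sqrt{L\,Q(f)} .
\end{equation}
Finally, $g''$ has total variation $2$, and $\int\kappa g=\int\kappa\,(g-g(0))=O(L)$. Hence
\[
\langle\lg-L,g\rangle=\int g(x)\log\frac{|x|}\theta\,dx+O(L)=\int\frac{x^2}2\Big(\log\frac{|x|}\theta-\frac32\Big)\omega(x)\,dx+O(L)=-n+O(L).
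\]
The theorem now follows from \eqref{eq:hook2} and $\frac12\log n!=nL-\frac n2+O(L)$.
\end{proof}

\section{Dissection of the Limit Shape}\label{sect:blocks}

\subsection{The local lattice scale}
Let $S_0:=\{x:|x|\le2\theta-\theta^{1/3}\}$. Given $x\in S_0$, we describe a vector $v=(m,j)$ by the sheared coordinates $m$ and $r=j-m\alpha(x)$. Let $\ell=\ell(x)$ be the least number for which the \emph{box}
\[
\{|m|\le\ell,\ |r|\le\ell^2\omega(x)\}
\]
contains two linearly independent vectors of $\Z^2$, and put
\[
b:=\ell\omega,\qquad\eps:=\ell^2\omega .
\]
Over a distance $\ell$, the slope of $N$ changes by about $b$, and $N$ leaves its tangent by about $\eps$.

\begin{lemma}\label{lem:lattice}
Let $x\in S_0$ and $R\ge1$. The following hold, with constants depending on $R$ where it occurs.
\begin{itemize}\itemsep=2pt
\item[(a)] Every nonzero $v\in\Z^2$ satisfies $|m|\eps+\ell|r|\ge1$. Moreover $\omega^{-1/3}\lesssim\ell\le\omega^{-1/2}\lesssim D$ and $1/b\lesssim D$. In particular $\eps\le1$, and $\eps\asymp1$ if $D\le R\theta^{1/3}$.
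\item[(b)] The box contains a fundamental parallelogram $\mathcal F$ of $\Z^2$ centered at $0$. A rectangle in $(m,r)$ with sides $M\times M'$ contains at most $(M+2\ell)(M'+2\eps)$ lattice points.
\item[(c)] There is a reduced fraction $p/q\in[0,1]$ with $q\le1/\eps\lesssim\theta^{1/3}$ and $|q\alpha-p|\le1/\ell$.
\item[(d)] If $x'\in S_0$ and $|x'-x|\le R\ell(x)$, then $\omega(x')\asymp\omega(x)$ and $\ell(x')\asymp\ell(x)$.
\item[(e)] Let $A\ge1$, and let $q_A$ be the least $m\ge1$ among the lattice vectors in the cone $|r|\le Amb$. The sum of $1/m$ over the lattice vectors in this cone with $1\le m\le R\ell$ is
$O(L/q_A+A\eps)=O(AL\eps)$.
\item[(f)] For $M\ge\ell/R$ there are $O(M^2b)$ lattice vectors with $M\le m\le RM$ and $|j-\nabla_mN(x)|\le RMb$. The same holds with $\nabla_mN(x-m)$ in place of $\nabla_mN(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The vector $v$ has a nonzero integer determinant with one of the two independent vectors in the box. This gives the first inequality and, in particular, $2\ell\eps\ge1$. For $\ell=\omega^{-1/2}$ the box would contain $(1,0)$ and $(1,1)$. Applying the first inequality to one of these two vectors gives $1\lesssim\eps+\ell D\omega\lesssim bD$. Hence also $\eps=b^2/\omega\gtrsim1/(D^2\omega)$.

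(b) The triangle spanned by $0$ and the two vectors contains an empty lattice triangle with vertex $0$. So the box contains a basis, and with it the centered parallelogram $\mathcal F$ of that basis. The count follows by comparing areas.

(c) The second successive minimum of the box is $1$ and its area is $4\ell\eps$. By Minkowski's second theorem, the first minimum is at most $1/(\ell\eps)$.

(d) Since $\ell\lesssim(\theta D)^{1/4}$, either $R\ell\le D/2$ or $D(x)\asymp D(x')\asymp\theta^{1/3}$. So $\omega(x')\asymp\omega(x)$. Since $|\alpha(x')-\alpha(x)|\lesssim b$, the vectors in the box at $x$ show that $\ell':=\ell(x')\lesssim\ell$. Conversely, those in the box at $x'$ have $|m|\le\ell'$ and $|r|\lesssim\ell\ell'\omega$ in the coordinates at $x$. This gives $\ell\lesssim\sqrt{\ell\ell'}$.

(e) If the lattice vectors in the cone with $m\le M$ lie on one ray, there are at most $M/q_A$ of them. Otherwise Pick's theorem bounds their number by $O(AM^2b)$. Sum over dyadic $M$, and note that $1/q_A\le(1+A)\eps$ by (a).

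(f) By \eqref{eq:shape}, the function $m\mapsto\nabla_mN(x)-m\alpha(x)$ has slope $O(M\omega)$. So the vectors in question lie in $O(M/\ell)$ rectangles with sides $\ell\times O(Mb)$, and (b) applies.
\end{proof}

\subsection{Blocks}
For a finite set $A$ of integers, we measure the equidistribution of $N$ modulo one by
\[
\eta(A):=\sup_{z\in\R}\frac1{|A|}\Big|\sum_{s\in A}\psi(N(s)+z)\Big| .
\]
Since $\psi(x)+x$ is nondecreasing, changing $N$ by at most $\delta$ changes $\eta$ by at most $2\delta$. For an interval $I$, let $\Delta_I$ be the maximum of $|A|\,\eta(A)$ over the subintervals $A\subset I$.

\begin{lemma}\label{lem:blocks}
There is an interval $S\subset S_0$, whose ends are at distance $\asymp\theta^{1/3}$ from $\pm2\theta$, and a partition of $S$ into \emph{blocks} $I=[c,c')$ with integer endpoints, such that, with $b_I:=b(c)$ and $\eps_I:=\eps(c)$,
\[
|I|\asymp\ell(c),\qquad\eta(I)\lesssim\eps_I,\qquad\sum_Ib_I\lesssim1,\qquad\sum_I\eps_I^2\lesssim L,\qquad\sum_Ib_I\Delta_I\lesssim L^2 .
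\]
\end{lemma}
\begin{proof}
We choose each endpoint $c$ so that some lattice point $(c,j)$ has $|j-N(c)|\lesssim\eps(c)$. The least integer in $S_0$ qualifies because $\eps\asymp1$ there. Given $c$, translate the box at $c$ so that its center lies on the tangent at abscissa $c+2\ell$. By Lemma~\ref{lem:lattice}(b) it contains a lattice point, and we take its abscissa as the next endpoint $c'\in[c+\ell,c+3\ell]$. We stop before leaving $S_0$.

On a block $I$, the function $N$ is within $O(\eps_I)$ of the segment joining the two lattice points. The slope $p/q$ of this segment is within $O(b_I)$ of $\alpha(c)$, so $1/q\lesssim\eps_I$ by Lemma~\ref{lem:lattice}(a). As $q$ divides $|I|$, the segment has $\eta\le1/(2q)$. Hence $\eta(I)\lesssim\eps_I$.

The image $\alpha(I)$ has length $\asymp b_I$. This gives the first sum, and also $\sum_I\eps_I^2\asymp\int_{\alpha(S)}\ell^3\omega\,d\alpha$. We split this integral according to the fraction from Lemma~\ref{lem:lattice}(c), for which
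\begin{equation}\label{eq:ellbound}
\ell\le\min\big((q\omega)^{-1/2},\,|q\alpha-p|^{-1}\big).
\end{equation}
If $0<p<q$, then $\omega$ is constant up to bounded factors where $|q\alpha-p|\le\frac12$, and the contribution of $p/q$ is $O(q^{-2})$. The fractions $0/1$ and $1/1$ each contribute $O\big(\int_{\alpha\gtrsim\theta^{-1/3}}\theta^{-1}\alpha^{-4}\,d\alpha\big)=O(1)$. The total is $O(L)$.

Finally, compare $N$ with its tangent at any $x\in I$, and apply the inequalities of Koksma and Erd\H os--Tur\'an \cite[Chap.~2]{KN}. With $\|\cdot\|$ the distance to the nearest integer,
\[
\Delta_I\lesssim|I|\eps_I+1+\sum_{k\le\theta}\frac1k\min\Big(\theta,\frac1{\|k\alpha(x)\|}\Big).
\]
Integration with respect to $\alpha$ gives the last bound.
\end{proof}

We fix this dissection. For $R\ge1$, two blocks are called \emph{far} if their distance is at least $R\max(|I|,|I'|)$, and \emph{near} otherwise. By Lemma~\ref{lem:lattice}(d), a block is near to only $O_R(1)$ blocks, and these have comparable values of $\ell$, $b$ and $\eps$.

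\section{The Cost of Rounding}\label{sect:lead}

Write $a_m:=\nabla_mN$. This function increases from $0$ to $m$.

\begin{theorem}\label{thm:lead}
With $\dd$ as in \eqref{eq:d},
\[
Q_0:=\frac12\sum_{s<t\in S}J_{t-s}\,B\big(N(t)-N(s)\big)=\dd\,\theta+O(L).
\]
\end{theorem}
\begin{proof}
On $(0,1)$ the second derivative of $B(m\alpha)$ is $-2m^2+2m\sum_{j=1}^{m-1}\delta_{j/m}$. Two integrations by parts therefore give
\[
I_m:=\frac1\theta\int B(m\alpha(x))\,dx=2\pi\int_0^1B(m\alpha)\sin\pi\alpha\,d\alpha=\frac{8m^2}{\pi^2}\Big(1-\frac\pi{2m}\cot\frac\pi{2m}\Big).
\]
Thus $\dd=\frac12\sum_mJ_mI_m$ and $I_m=\frac23+O(m^{-2})$.

The terms with $m=t-s>\theta$ contribute $O(1)$ to both $Q_0$ and $\dd\theta$. For $m\le\theta$, the sum of $B(a_m(s))$ over $s,s+m\in S$ differs from the corresponding integral by $O(m)$. Errors $O(m)$ are admissible, since $\sum_{m\le\theta}mJ_m\lesssim L$.

If $m\le\theta^{1/3}$, then $a_m(x)=m\alpha(x+\frac m2)+O(m^3\theta^{-1/2}D^{-3/2})$, and this error integrates to $O(m^3\theta^{-2/3})=O(m)$. The two missing ends contribute $O(m)$ to $\theta I_m$, because $B(m\alpha)\le m\min(\alpha,1-\alpha)$. So the integral is $\theta I_m+O(m)$.

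If $\theta^{1/3}<m\le\theta$, we restrict the integral, at a cost $O(m)$, to those $x$ for which $x$ and $x+m$ are at distance at least $m$ from $\pm2\theta$. There
\[
a_m'\asymp m\omega,\qquad a_m''=O(m\omega/D),\qquad a_m'''=O(m\omega/D^2).
\]
The periodic function $B-\frac16$ has mean zero. Two integrations by parts bound $\int(B(a_m)-\frac16)\,dx$ in terms of the boundary values $1/a_m'=O(\sqrt{\theta/m})=O(m)$ and of the size and variation of $a_m''/(a_m')^3$, which are $O(\theta L/m^2)$. So the integral is $\theta I_m+O(m+\theta L/m^2)$. These errors, weighted by $J_m$, sum to $O(L)$.
\end{proof}

\section{The Flux and the Divisor Function}\label{sect:flux}

The first variation of $Q_0$ under a deformation of $N$ is governed by the \emph{flux}
\[
\Pi(c):=\sum_{m\ge1}J_m\int_{c-m}^c\psi(a_m(x))\,\mathbf 1_{x,\,x+m\in S}\,dx\qquad(c\in S).
\]
For a straight line of slope $\alpha$ it would formally be $\sum_mmJ_m\psi(m\alpha)$. This series is the boundary value of $\im\Phi$, where
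\[
\Phi(\tau):=\frac1\pi\sum_{m,k\ge1}\frac{mJ_m}k\,e(km\tau),\qquad\tau=\alpha+iy,\quad y>0.
\]
For $y\le\frac12$ we have $|\im\Phi|\lesssim\log(1/y)$ and $|\Phi|\lesssim\log^2(1/y)$. The following estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:lambert}
Let $1/\theta\le y\le1$, and let $\nu=|q\tau-p|$ be minimal among all integers $q\ge1$ and $p$. Then $\nu\le\sqrt{2y}$, $q\nu\le2$, and
\[
|\Phi'(\tau)|=\frac1{\pi\nu}\log\frac1{q\nu}+O\Big(\frac1\nu+\frac L{\sqrt y}\Big)=O\Big(\frac L\nu\Big).
\]
\end{lemma}

If $\alpha=\alpha(x)$ with $x\in S$ and $b(x)\lesssim y\le1$, then Lemmas~\ref{lem:lattice}(a) and~\ref{lem:lambert} give
\begin{equation}\label{eq:grad}
\nu\gtrsim1/\ell(x),\qquad|\Phi'(\tau)|\lesssim L\,\ell(x).
\end{equation}
Let $\tilde b$ be the piecewise linear function on $[0,1]$ that takes the value $b(c)$ at $\alpha(c)$ for every block endpoint $c$, and is constant on each side of $\alpha(S)$. Its slope is bounded. On the half-strip $0\le\alpha\le1$, $y\ge0$ we put
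\[
\tilde\Phi(\alpha+iy):=\Phi\big(\alpha+i\max(y,\tilde b(\alpha))\big),\qquad P(x):=\im\tilde\Phi(\alpha(x)).
\]
Then $P=O(L)$, $P(x)=0$ for $|x|\ge2\theta$, and $|P'|\lesssim Lb$ on $S$.

\subsection{Approximation of the flux}

\begin{lemma}\label{lem:flux}
For $c\in S$ there holds $\Pi(c)=P(c)+O(L\,\eps(c))$.
\end{lemma}
\begin{proof}
All local quantities are taken at $c$. As $\Pi$ and $P$ are $O(L)$, we may assume that $\eps$ is below a small constant. Then $[c-D/2,c+D/2]\subset S$ by Lemma~\ref{lem:lattice}(a). By \eqref{eq:grad} we may replace $P(c)$ by
\[
P^*:=2\im\Phi(\alpha+ib)-\im\Phi(\alpha+2ib)=\sum_mmJ_m\int\psi(m\alpha+mb\xi)\,\frac{6\,d\xi}{\pi(1+\xi^2)(4+\xi^2)} .
\]
We split the sums over $m$ in $\Pi(c)$ and $P^*$ by a smooth dyadic partition of unity $\chi_-+\sum_M\chi_M+\chi_+$. Here $\chi_-$ lives on $m\lesssim\ell$, each of the $O(L)$ functions $\chi_M$ lives on $[M,4M]$ with $8\ell\le M\le M_0$, and $\chi_+$ lives on $m\ge M_0$. The threshold is $M_0\asymp1/b$, with a constant so small that $M_0\le D/16$.

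\smallskip\emph{Large $m$.} For $m\ge M_0$ and $c-m\le x\le c$ we have $a_m'(x)\gtrsim M_0\omega$. On the range of integration, $a_m'$ has at most two intervals of monotonicity. Since $\psi(a_m)=(B(a_m))'/(2a_m')$, the contribution to $\Pi(c)$ is $O(1/(M_0^2\omega))=O(\eps)$.

In $P^*$, the coefficients $\chi_+(m)mJ_m$ have total variation $O(b)$. For $y\in\{b,2b\}$, the partial sums of $e(km\tau)$ over $m\ge M_0$ are $O(\ell e^{-2\pi kM_0b})$ by \eqref{eq:grad}. Summation by parts bounds the contribution by $O(\ell b)=O(\eps)$.

\smallskip\emph{Reduction to a lattice sum.} For real $m\le D/2$, the function
\[
\rho(m,T):=N(c+(1-T)m)-N(c-Tm)-m\alpha\qquad(0\le T\le1)
\]
satisfies $-\partial_T\rho\asymp m^2\omega$. Both $\rho$ and its derivatives with respect to $\log m$ and $T$ up to order two are $O(m^2\omega)$. Let $T(m,r)$ be its inverse, extended by the values $1$ and $0$. Let $T_0(\xi)$ be the upper tail of the probability density in $P^*$, and put
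\[
K(m,r):=T(m,r)-T_0\big(r/(mb)\big).
\]
The $m$-th terms of $\Pi(c)$ and $P^*$ are $mJ_m$ times the integrals of $\psi(a)=\lfloor a\rfloor+\frac12-a$ against two probability measures whose tails differ by $K$. So the difference of these terms is
\begin{equation}\label{eq:K}
mJ_m\Big(\sum_{j\in\Z}K(m,j-m\alpha)-\int K(m,r)\,dr\Big).
\end{equation}

\emph{Small $m$.} For $m\lesssim\ell$ we have $|K|\lesssim(1+|r|/mb)^{-3}$. Lemma~\ref{lem:lattice}(e) with $A=1,2,4,\dots$ bounds the total contribution of these $m$ by $O(L\eps)$.

\smallskip\emph{Intermediate $m$.} Put $K_M:=\chi_M(m)\,mJ_m\,K$. We show that the sum of \eqref{eq:K} against $\chi_M$ is $O(\eps)$. The function $m\mapsto\int K_M\,dr=\chi_M\,mJ_m\int_0^1\rho\,dT$ has second derivative $O(\omega/M)$, so its sum over the integers is $\iint K_M+O(\omega)$.

It remains to compare $\sum_{v\in\Z^2}K_M(v)$ with $\iint K_M$. As $\mathcal F$ is centrally symmetric, $K_M(v)-\int_{v+\mathcal F}K_M$ is bounded by
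\[
\eps\sup_{v+\text{box}}|\partial_rK_M|+\sup_{|t|\le\ell}\big|K_M(m+t,r)+K_M(m-t,r)-2K_M(m,r)\big| .
\]
We have
\[
|\partial_rK_M|\lesssim\frac{\mathbf 1_{|r|\lesssim M^2\omega}}{M^3\omega}+\frac{(1+|r|/Mb)^{-4}}{M^2b},
\]
so the first terms sum to $O(\eps)$ by Lemma~\ref{lem:lattice}(b).

The function $T$ is Lipschitz with $\partial_mT=O(1/M)$. Off the two curves $r=\rho(m,0)$ and $r=\rho(m,1)$, whose slopes are $O(M\omega)$, it satisfies $\partial_m^2T=O(M^{-2})$. By Lemma~\ref{lem:lattice}(f), $O(M^2b)$ lattice points lie within horizontal distance $\ell$ of these curves, and each has a second difference $O(\ell M^{-2})$. At all other points the second difference is $O\big(\ell^2M^{-3}(1+|r|/M^2\omega)^{-3}\big)$. Both groups sum to $O(\eps)$.
\end{proof}

\subsection{The Dirichlet integral}

\begin{lemma}\label{lem:dirichlet}
Let $\cU:=\{0<\alpha<1,\ y>\tilde b(\alpha)\}$. Then
\[
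\iint_{\cU}|\Phi'|^2=2\pi\G+o(L^4).
\]
For fixed $\delta>0$, the part with $\alpha\notin[\delta,1-\delta]$ contributes $O(\delta L^4)$. The integral of $|\nabla\tilde\Phi|^2$ over the rest of the half-strip, below $\cU$, is $O(L^3)$.
\end{lemma}
\begin{proof}
Below $\cU$, a block contributes $O(L^2\eps_I^2)$ by \eqref{eq:grad}. The two end pieces have width and height $\asymp\theta^{-1/3}$, and since $\nu\ge y$ they contribute $O(L^2)$. This proves the last claim.

The region $y>1$ contributes $O(1)$. Split the remainder of $\cU$ into the sets $\cU_{p/q}$ on which $p/q$ is the minimizer of Lemma~\ref{lem:lambert}, and write $\varrho=|\tau-p/q|=\nu/q$. The set $\cU_{p/q}$ lies in a half-annulus
\begin{equation}\label{eq:annulus}
(\theta q)^{-1/2}\lesssim\varrho\le2q^{-2}.
\end{equation}
Indeed, over $\alpha(S)$ we have $1\lesssim\ell q\varrho$ by \eqref{eq:grad}, and $\ell=b/\omega\lesssim\theta\varrho$. Elsewhere $\varrho\ge y\gtrsim\theta^{-1/3}$. In particular $q\lesssim\theta^{1/3}$.

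Conversely, let $\delta\le p/q\le1-\delta$. For $C_\delta$ large, $\cU_{p/q}$ contains the sector
\[
y\ge\delta\varrho,\qquad C_\delta(\theta q)^{-1/2}\le\varrho\le C_\delta^{-1}q^{-2}.
\]
The fraction $p/q$ is the minimizer there, because $|q\tau-p|^2<y$ while $|q\tau-p|\,|q'\tau-p'|\ge y$ for any independent $(q',p')$. Furthermore, $(q,p)$ and a Farey neighbor with $q'\le q$ are independent vectors with $|m|\le q$ and $|r|\le2/q$. Hence $\ell\lesssim q+(q\omega)^{-1/2}$, which gives $b\lesssim_\delta(\theta q)^{-1/2}$ and so $\tilde b<y$.

By \eqref{eq:annulus}, the square of the error term in Lemma~\ref{lem:lambert} integrates to $O(L^3)$. The square of the main term integrates over the half-annulus to
\[
\frac1{\pi q^2}\int\log^2\frac1{q^2\varrho}\,\frac{d\varrho}\varrho=\frac1{3\pi q^2}\bigg(\Big(\frac{L-3\log q}2\Big)^3+O(L^2)\bigg).
\]
Over the sector we get the same, up to a factor $1+O(\delta)$ and with $O_\delta(L^2)$ as the error. A fixed interval of length $\mu$ contains $\sim3\mu M^2/\pi^2$ reduced fractions with $q\le M$. Summing over the fractions and letting $\delta\to0$ we obtain, up to $o(L^4)$,
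\[
\frac6{\pi^2}\cdot\frac1{3\pi}\int_0^{L/3}\Big(\frac{L-3t}2\Big)^3dt=\frac{L^4}{48\pi^3}=2\pi\G .
\]
Apart from $O_\delta(1)$ exceptions, only fractions within $2\delta$ of $0$ or $1$ contribute to the part with $\alpha\notin[\delta,1-\delta]$. This gives the remaining claim.
\end{proof}

\subsection{The optimal deformation}
The continuous counterpart of $Q$ is
\[
E(F):=\frac12\iint_{x<x'}\Big(\frac{F(x')-F(x)}{x'-x}\Big)^2dx\,dx' ,
\]
with bilinear form $E(\cdot,\cdot)$. By Douglas's formula, $E(F)$ is $\pi/2$ times the Dirichlet integral of the harmonic extension of $F$ to the upper half-plane.

\begin{theorem}\label{thm:u}
Let $0<\delta<\frac14$ and $n\ge n_0(\delta)$. There is a Lipschitz function $u$, supported where $\frac\delta2\le\alpha(x)\le1-\frac\delta2$, such that
\[
|u|\lesssim L^2,\qquad|u'|\lesssim Lb,\qquad\int u^2\lesssim\theta,\qquad E(u)\le(1+\delta)\,\G,
\]
and such that, for all compactly supported Lipschitz functions $F$,
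\begin{align}
\int P\,dF&=-2E(u,F)+O\big(\sqrt\delta\,L^2\sqrt{E(F)}\,\big),\label{eq:PF}\\
\int P\,du&=-2\G+O\big(\sqrt\delta\,L^4\big).\label{eq:Pu}
\end{align}
\end{theorem}
\begin{proof}
Let $0\le\zeta\le1$ be smooth on the closed half-strip, equal to $1$ on $[\delta,1-\delta]\times[0,1]$ and supported in $[\frac\delta2,1-\frac\delta2]\times[0,2]$. Put
\[
\Theta:=\zeta\tilde\Phi,\qquad u(x):=\frac1\pi\re\Theta(\alpha(x)).
\]
The pointwise bounds follow from $|\tilde\Phi|\lesssim L^2$ and \eqref{eq:grad}. The Fourier coefficients of $\Phi$ are square summable. So $\sup_y|\Phi(\alpha+iy)|$ lies in $L^2(d\alpha)$ by the Hardy--Littlewood maximal theorem, which gives $\int u^2\lesssim\theta$.

Since $\iint|\tilde\Phi|^2=O(1)$, Lemma~\ref{lem:dirichlet} yields
\[
\iint|\nabla\re\Theta|^2\le2\pi\G+o(L^4),\qquad\iint|\bar\partial\Theta|^2\lesssim L^3,\qquad\iint|\nabla(\tilde\Phi-\Theta)|^2\lesssim\delta L^4 .
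\]
It also shows that the Jacobian of $\Theta$ integrates to $2\pi\G+O(\delta L^4)$. These integrals are unchanged by the conformal map $\tau\mapsto-2\theta\cos\pi\tau$ onto the upper half-plane, under which $\im\tilde\Phi$ has boundary values $P$. The bound on $E(u)$ is now Dirichlet's principle.

Extend $F$ harmonically. By Stokes's theorem $\int P\,dF=\iint d\im\tilde\Phi\wedge dF$. Up to the error in \eqref{eq:PF}, we may replace $\tilde\Phi$ by $\Theta$ and then apply the Cauchy--Riemann equations to $\Theta$. The result is $-\iint\nabla\re\Theta\cdot\nabla F=-2E(u,F)$.

Likewise $\int P\,du=\frac1\pi\iint d\im\tilde\Phi\wedge d\re\Theta$. Up to $O(\sqrt\delta L^4)$, this is $-1/\pi$ times the integral of the Jacobian of $\Theta$, which proves \eqref{eq:Pu}.
\end{proof}

\part*{Part II: The Maximal Dimension}

\section{Expansion of the Maximal Dimension}\label{sect:main}

\begin{theorem}\label{thm:main}
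With $\dd$ as in \eqref{eq:d} there holds, as $n\to\infty$,
\[
\log\frac{\dmax}{\sqrt{n!}}=-\dd\sqrt n+\frac{(\log n)^4}{1536\,\pi^4}+o\big((\log n)^4\big).
\]
\end{theorem}

By Thm.~\ref{thm:hook} it suffices to prove two statements:
\begin{itemize}\itemsep=2pt
\item every $\lambda\vdash n$ satisfies $Q(f)\ge\dd\theta-\G-o(L^4)$;
\item some $\lambda\vdash n$ with $\langle W,h\rangle=0$ satisfies $Q(f)\le\dd\theta-\G+o(L^4)$.
\end{itemize}
They are established in Sects.~\ref{sect:upper} and~\ref{sect:lower}.

\subsection{An averaging inequality}
Let $\Gamma(w)$ be the number of pairs of integers $i,i'\ge0$ with $i+i'+1<w$. Although $\Gamma$ vanishes for $w\le1$, it controls small differences of means on equidistributed sets.

\begin{lemma}\label{lem:average}
Let $f+N$ be integer-valued on $\Z$, let $A,A'\subset\Z$ be finite and nonempty, and let $\delta\ge0$. Then
\[
\frac1{|A||A'|}\sum_{s\in A,\,t\in A'}\Gamma\big(|f(s)-f(t)|-\delta\big)\ge\frac12\big(|\bar f_A-\bar f_{A'}|-\delta-\eta(A)-\eta(A')\big)_+^2 .
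\]
\end{lemma}
\begin{proof}
Assume $\bar f_A\ge\bar f_{A'}$. The number of $i\ge0$ with $f(s)-\frac12-i>z$ is at least
\[
\lceil f(s)-\tfrac12-z\rceil=f(s)-z-\psi\big(N(s)+\tfrac12+z\big).
\]
So its mean over $s\in A$ is at least $(\bar f_A-\eta(A)-z)_+$. In the same way, for almost all $z$, the number of $i'\ge0$ with $f(t)+\frac12+i'<z$ has mean at least $(z-\bar f_{A'}-\eta(A'))_+$ over $t\in A'$.

Apply the first bound with $z=f(t)+\frac12+i'+\delta$, and then the second one. With $z_0:=\bar f_A-\eta(A)-\delta$, the left side of the claim is at least
\[
\frac1{|A'|}\sum_{t\in A'}\sum_{i'\ge0}\big(z_0-f(t)-\tfrac12-i'\big)_+\ge\int_{-\infty}^{z_0}\big(z-\bar f_{A'}-\eta(A')\big)_+\,dz .\qedhere
\]
\end{proof}

\subsection{The bound for all diagrams}\label{sect:upper}
Let $\lambda\vdash n$. Write $I(s)$ for the block containing $s$, and define, with a large absolute constant $C_0$,
\[
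X:=\sum_{s<t\in S}J_{t-s}\,\Gamma\big(|f(t)-f(s)|-C_0\eps_{I(s)}\big).
\]
We will prove that, uniformly in $\lambda$,
\begin{equation}\label{eq:key}
Q(f)\ge Q_0+X-\big(2\sqrt\G+o(L^2)\big)\sqrt X-o(L^4).
\end{equation}
Minimizing over $X\ge0$ and using Thm.~\ref{thm:lead} then gives $Q(f)\ge\dd\theta-\G-o(L^4)$.

We call a term \emph{negligible} if it is $O(L^3+L^{3/2}\sqrt X)$. Since $w\lesssim1+\sqrt{\Gamma(w)}$, Lemma~\ref{lem:chain} gives
\begin{equation}\label{eq:osc}
\osc_Sf\lesssim L+\sqrt{LX}.
\end{equation}
In particular, $L\osc_Sf$ is negligible.

\subsubsection*{Step 1: linearization}
For integers $j,k$ and real $a$ we have the identity
\begin{equation}\label{eq:identity}
\tfrac12(j-a)^2=\tfrac12(a-k)(k+1-a)+\big(k+\tfrac12-a\big)(j-a)+\tfrac12(j-k)(j-k-1).
\end{equation}
If $k-\delta\le a\le k+1+\delta$ with $\delta\lesssim1$, then the last term is at least $\Gamma(|j-a|-\delta)$. The first term is then $\frac12B(a)+O(\delta)$, and exactly $\frac12B(a)$ if $k=\lfloor a\rfloor$.

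We use \eqref{eq:identity} with $j=\nabla_mY(s)$ and $a=a_m(s)$, and with a smoothed version of $k=\lfloor a\rfloor$. On a block $I=[c,c')$ with $|I|<m$, let $k_m(x):=\lfloor a_m(x)\rfloor$. On a block with $|I|\ge m$, let $k_m$ be the linear interpolant of the values of $\lfloor a_m\rfloor$ at $c$ and $c'$. Put
\[
p_m(x):=\big(k_m(x)+\tfrac12-a_m(x)\big)\,\mathbf 1_{x,\,x+m\in S}.
\]
If $|I|\ge m$, then $k_m(s)$ is a convex combination of two integers $k$, both admissible with $\delta=O(mb_I)\le C_0\eps_I$. We take the same combination of \eqref{eq:identity}. These integers differ from $\lfloor a_m(s)\rfloor$ only if $a_m$ takes an integer value $j'$ on $(c,c']$. Let $V_I$ be the set of such vectors $(m,j')$ with $m\le|I|$. They lie in a cone $|r|\lesssim mb_I$, so Lemma~\ref{lem:lattice}(e) gives
\begin{equation}\label{eq:VI}
\sum_{v\in V_I}mJ_m\lesssim L\eps_I .
\end{equation}
The total loss in the first terms of \eqref{eq:identity} is therefore $O\big(\sum_I|I|b_I\cdot L\eps_I\big)=O(L^2)$.

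Extend $f$ to $\R$ by $f(x):=f(\lfloor x\rfloor)$. The function $p_m$ has total variation $O(m)$ and vanishes for $m>4\theta$. So replacing each sum $\sum_sp_m(s)\nabla_mf(s)$ by the corresponding integral costs $O(L\osc_Sf)$ in total. Dropping from $Q$ the pairs not contained in $S$, we obtain, up to negligible terms,
\begin{equation}\label{eq:step1}
Q(f)\ge Q_0+X+\Lambda(f),\qquad\Lambda(f):=\sum_mJ_m\int p_m\,\nabla_mf\,dx .
\end{equation}

\subsubsection*{Step 2: passing to block means}
Let $\bar f$ be the step function with value $\bar f_I$ on $I$. We show that $\Lambda(f-\bar f)$ is negligible.

Let $Z$ be the primitive of $f-\bar f$ that vanishes at all block endpoints, and let $X_I$ be the part of $X$ with $s,t\in I$. If an integer $x$ splits $I$ into $A$ and $A'$, then $|Z(x)|=|A||A'|\,|\bar f_A-\bar f_{A'}|/|I|$. Since $J_{t-s}\ge|I|^{-2}$ on $I$, Lemma~\ref{lem:average} gives
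\[
\sigma_I:=\frac1{|I|}\max_I|Z|\lesssim\frac{\Delta_I}{|I|}+\eps_I+\sqrt{X_I}.
\]
By Lemma~\ref{lem:blocks} and the Cauchy--Schwarz inequality, $L\sum_I\eps_I\sigma_I$ is thus negligible. Now
\[
\Lambda(f-\bar f)=-\sum_mJ_m\int\nabla_mZ\,dp_m ,
\]
and the measure $dp_m$ has four parts.
\begin{itemize}\itemsep=3pt
\item There are two bounded jumps at the ends of its range. As $|\nabla_mZ|\le m\osc_Sf$, they contribute $O(L\osc_Sf)$.
\item There is the density $-a_m'(x)$, which is $O\big(m\min(\omega(x),\omega(x+m))\big)$ by \eqref{eq:shape}. It contributes $O(L\int_S|Z|\,\omega)=O(L\sum_I\eps_I\sigma_I)$.
\item For each $v\in V_I$ there is a unit mass spread uniformly over $I$. It contributes at most $2mJ_m|I|^{-1}$ times the maximum of $|Z|$ within distance $|I|$ of $I$. By \eqref{eq:VI} and Lemma~\ref{lem:lattice}(d), these terms sum to $O(L\sum_I\eps_I\sigma_I)$.
\item There is a unit mass at each $x$ where $a_m(x)$ is an integer and $m$ exceeds the length of the block. It contributes at most $J_m(|Z(x)|+|Z(x+m)|)$. If $x$ or $x+m$ lies in $I$, then $m\gtrsim|I|$ by Lemma~\ref{lem:lattice}(d). By Lemma~\ref{lem:lattice}(f), there are $O(M^2b_I)$ such masses with $M\le m\le2M$. Each dyadic range thus contributes $O(\eps_I\sigma_I)$ per block, and the total is again $O(L\sum_I\eps_I\sigma_I)$.
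\end{itemize}

\subsubsection*{Step 3: the energy of the block means}
Put
\[
\cQ:=\frac12\sum_{I<I'}w_{II'}\big(\bar f_I-\bar f_{I'}\big)^2,\qquad w_{II'}:=\frac{|I||I'|}{\operatorname{diam}(I\cup I')^2}.
\]
Since $\sum_{I'}w_{II'}\lesssim1$, Lemmas~\ref{lem:average} and~\ref{lem:blocks} and the triangle inequality give
\begin{equation}\label{eq:QX}
\sqrt\cQ\le\sqrt X+O(\sqrt L).
\end{equation}
Adjacent blocks have $w_{II'}\asymp1$. Hence the jumps $[\bar f]_c$ at the inner block endpoints satisfy $\sum_c[\bar f]_c^2\lesssim\cQ$.

We have $\Lambda(\bar f)=\sum_c[\bar f]_c\sum_mJ_m\int_{c-m}^cp_m$. By \eqref{eq:VI}, the inner sum differs from $\Pi(c)$ by $O(L\eps(c))$. Let $F$ interpolate the values $\bar f_I$ linearly between the midpoints of the blocks, and let it be constant on the two remaining half-blocks. Then Lemma~\ref{lem:flux} and $|P'|\lesssim Lb$ give
\begin{equation}\label{eq:step3}
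\Lambda(\bar f)=\int_SP\,dF+O\big(L^{3/2}\sqrt\cQ\,\big).
\end{equation}

\subsubsection*{Step 4: the sharp constant}
Fix $R\ge1$ and $\delta$, and take $u$ from Thm.~\ref{thm:u}. Split $E=E_{\rm far}+E_{\rm near}+E_{\rm out}$ according to whether $x,x'$ lie in far blocks, in near blocks, or not both in $S$. The numbers $o_I:=|I|\sup_I|F'|$ satisfy $\sum_Io_I^2\lesssim\cQ$, and $|F-\bar f_I|\le o_I$ on $I$. Consequently
\[
E_{\rm near}(F)\lesssim_R\cQ,\qquad\sqrt{E_{\rm far}(F)}\le\big(1+O(R^{-1/2})\big)\sqrt\cQ .
\]
Subtract from $F$ its mean, reflect it at both ends of $S$, and cut it off smoothly on the scale $\theta$ outside $[-2\theta,2\theta]$. This standard extension increases the energy over $S\times S$ by at most a constant factor. So the case $R=1$ gives $E(F)\lesssim\cQ$. The set $[-2\theta,2\theta]\setminus S$ is covered by the mirror images of $O(1)$ blocks, so that $\int_{\R\setminus S}P\,dF=O(L\sqrt\cQ)$.

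For $u$ we have $E_{\rm near}(u)\lesssim_R\sum_I(L\eps_I)^2\lesssim L^3$ and $E_{\rm out}(u)\lesssim_\delta\theta^{-1}\int u^2\lesssim1$. We apply \eqref{eq:PF}, followed by the Cauchy--Schwarz inequality in each of the three parts of $E(u,F)$. This gives
\[
\Big|\int_SP\,dF\Big|\le\Big(2\sqrt\G+O\big((\sqrt\delta+R^{-1/2})L^2\big)+O_{R,\delta}(L^{3/2})\Big)\sqrt\cQ .
\]
As $R$ and $\delta$ are arbitrary, this estimate, Step~2 and \eqref{eq:step1}--\eqref{eq:step3} prove \eqref{eq:key}.

\subsection{Construction of a diagram of large dimension}\label{sect:lower}
Fix $R$ and $\delta$, and take $u$ from Thm.~\ref{thm:u}. Since $u'=o(1)$, the slope of $N+u$ lies in $[0,1]$. So for $0\le U<1$ the function
\[
Y(s):=\lfloor N(s)+u(s)+U\rfloor
\]
is the profile of a partition with $\langle W,h\rangle=0$. We draw $U$ uniformly at random and estimate the expectation of $Q(f)$. The size of the partition is corrected at the end.

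\subsubsection*{Step 1: the expected energy}
Write $a=N(t)-N(s)$ and $w=u(t)-u(s)$. The integer $Y(t)-Y(s)$ has mean $a+w$ and variance $B(a+w)$. Hence
\begin{equation}\label{eq:expect}
\begin{gathered}
\tfrac12\,\mathbb E\big(f(t)-f(s)\big)^2=\tfrac12\big(w^2+B(a+w)\big)=\tfrac12B(a)+\psi(a)w+\Psi(a,w),\\
\Psi(a,w):=\int_0^w\big(\lfloor a+z\rfloor-\lfloor a\rfloor\big)\,dz .
\end{gathered}
\end{equation}
The pairs with exactly one point in $S$ contribute $O(L)+O_\delta(1)$ to $\mathbb E\,Q(f)$. For pairs outside $S$ we have $w=0$ and $B(a)\le|g(t)-g(s)|$. Those at distance $m$ sum to $O(\min(m,\theta^{1/3}))$, so together they contribute $O(L)$.

Inside $S$, the first terms on the right of \eqref{eq:expect} sum to $Q_0$. In the second terms we replace sums by integrals as before, at a cost $O(L\|u\|_\infty)=O(L^3)$. By Lemma~\ref{lem:flux} and \eqref{eq:Pu}, what remains is
\begin{equation}\label{eq:linear}
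\sum_s\Pi(s)\big(u(s)-u(s-1)\big)=\int P\,du+O\Big(\sum_I(L\eps_I)^2\Big)=-2\G+O\big(\sqrt\delta\,L^4\big).
\end{equation}

\subsubsection*{Step 2: the terms $\Psi$ for far blocks}
For fixed $w$, the mean of $\Psi(a,w)$ over $s\in I$, $t\in I'$ is at most $\frac12w^2+2\eta(I')|w|$. Moreover, $\Psi(a,\cdot)$ is convex with minimum $0$ at $0$, and $u$ varies by $O(L\eps_I)$ on $I$. So with the true values of $w$, the mean is at most
\[
\frac12\Big(\inf_{x\in I,\,x'\in I'}|u(x')-u(x)|+O(L\eps_I+L\eps_{I'})\Big)^2 .
\]
On far blocks $J_{t-s}=(1+O(1/R))(x'-x)^{-2}$. By the triangle inequality, they contribute at most
\begin{equation}\label{eq:far}
\big(1+O(1/R)\big)\big(\sqrt{E(u)}+O(L^{3/2})\big)^2\le\G+O\big((\delta+1/R)L^4\big).
\end{equation}

\subsubsection*{Step 3: the terms $\Psi$ for near blocks}
In this step constants depend on $R$ and $\delta$. Only blocks $I=[c,c')$ near the support of $u$ matter, and on these $\omega\asymp1/\theta$. For $s\in I$ and $m=t-s\lesssim|I|$ we have $|w|\lesssim Lmb_I$ and
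\[
\Psi(a,w)\le|w|\cdot\#\{j\in\Z:|j-a|\le|w|\}.
\]
The vectors $(m,j)$ counted here lie in the cone of Lemma~\ref{lem:lattice}(e) at $c$, with $A\asymp L$. Let $(q_I,p_I)$ be a vector of least first coordinate in this cone. The contribution of the near blocks is then
\[
\lesssim\sum_IL\eps_I\Big(\frac L{q_I}+L\eps_I\Big)\lesssim L^2\sum_I\frac{\eps_I}{q_I}+L^3 .
\]
Let $p/q$ be the fraction of Lemma~\ref{lem:lattice}(c) at $c$. If $p_I/q_I\ne p/q$, the determinant of the two vectors gives $1\le(1+A)q_I/\ell(c)$. These blocks contribute $O(L\sum_Ib_I)=O(L)$ to the last sum.

If $p_I/q_I=p/q$, then \eqref{eq:ellbound} holds on $I$ up to a constant factor, and $|\alpha-p/q|\lesssim Lb_I\lesssim L(\theta q)^{-1/2}$ there. Since $\eps_I\asymp\int_{\alpha(I)}\ell\,d\alpha$, the blocks belonging to a given fraction contribute
\[
\lesssim\frac1q\int_{|t|\lesssim L(\theta q)^{-1/2}}\min\Big(\sqrt{\theta/q},\frac1{q|t|}\Big)\,dt\lesssim\frac{\log L}{q^2}.
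\]
Altogether $\sum_I\eps_I/q_I\lesssim L\log L$, so the near blocks contribute $O(L^3\log L)$.

We combine this with \eqref{eq:linear}, \eqref{eq:far} and Thm.~\ref{thm:lead}. For $n\ge n_0(R,\delta)$, some value of $U$ gives
\begin{equation}\label{eq:constructed}
Q(f)\le\dd\theta-\G+O\big((\sqrt\delta+1/R)L^4\big),
\end{equation}
with an absolute implied constant.

\subsubsection*{Step 4: adjusting the size}
This partition has $\|f\|_\infty\lesssim L^2$. It has $n+O(\theta)$ boxes, because $\int|u|\lesssim\theta$. Consider the bits $Y(s)-Y(s-1)$. In every interval, the number of ones is $\int\alpha+O(L^2)$. Exchanging a zero at position $s$ with a one at position $t$ changes the size by $t-s$.

We make $O(1)$ exchanges between $[-\theta,-\theta/2]$ and $[\theta/2,\theta]$ to bring the deficit $m:=n-|\lambda|$ into $[\theta,3\theta]$. On the interval $[-\frac{m+\theta}2,-\frac m2]$ we have $\alpha<0.42$, and on its translate by $m$ we have $\alpha\ge\frac12$. Hence it contains a zero at some $s$ such that there is a one at $s+m$. Exchanging these gives a partition of exactly $n$.

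Each exchange adds $\pm1$ to $f$ on a subinterval of $[-2\theta,2\theta]$. This preserves $\langle W,h\rangle=0$ and changes $Q(f)$ by $O(L(1+\|f\|_\infty))=O(L^3)$. So \eqref{eq:constructed} persists. As $R$ and $\delta$ are arbitrary, Thm.~\ref{thm:main} is proved.\qed

\section{The Shape of the Maximal Diagrams}\label{sect:shape}

\begin{corollary}\label{cor:shape}
Let $Y$ be the profile of a partition of $n$ of maximal dimension. Then
\[
\max_{s\in\Z}|Y(s)-N(s)|=O\big((\log n)^{5/2}\big).
\]
Moreover, for fixed $M$ and all but $o(\sqrt n)$ integers $|s|\le2\sqrt n$, there is a real number $U$ such that $Y(t)=\lfloor N(t)+U\rfloor$ for $s\le t\le s+M$.
\end{corollary}
\begin{proof}
Thms.~\ref{thm:hook} and~\ref{thm:main} together with \eqref{eq:key} give $Q(f)=O(\theta)$, $X=O(L^4)$ and $\langle W,h\rangle=O(L^4)$. By \eqref{eq:osc}, $\osc_Sf=O(L^{5/2})$.

We have $\sum_sf(s)=O(1)$. Since $W\gtrsim\theta^{-1/3}$ for $|s|\ge2\theta+\theta^{1/3}$, the bound \eqref{eq:sup} gives $\sum_{s\notin S}|f(s)|=o(\theta)$. Hence $\bar f_S=o(1)$, which proves the first claim on $S$. Outside $S$ it follows because $g=O(1)$ there and $h$ decreases away from $0$.

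For the second claim it suffices that $\osc f<1$ on the window, since we can then take for $U$ the maximum of $f$ there. Suppose $|\nabla_mf(s)|\ge1$ for some $m\le M$, with $s,s+m\in S$. Then either this pair contributes at least $M^{-2}$ to $X$, or $\|a_m(s)\|\le C_0\eps_{I(s)}$. The first case occurs $O_M(L^4)$ times. Given $\delta>0$, there are $O_\delta(L)$ blocks with $C_0\eps_I>\delta$, each of length $O(\sqrt\theta)$. Finally, the limiting proportion of $s$ with $\|a_m(s)\|\le\delta$ tends to zero with $\delta$.
\end{proof}

\appendix
\part*{Appendix}

\section{The Lambert Series Near a Rational Point}\label{app}

We prove Lemma~\ref{lem:lambert} by the Mellin transform method that goes back to Wigert \cite{Wi}. Dirichlet's approximation theorem gives $\nu\le\sqrt{2y}$. Since $qy\le\nu$, we get $q\le\sqrt{2/y}$ and $q\nu\le2$. We have $m^2J_m=1+O(m^{-2})$ and $|e(-m\tau)-1|\gtrsim\nu$. So, with $\sigma_0$ the divisor function,
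\[
\Phi'(\tau)=2i\sum_{m\ge1}\frac{m^2J_m}{e(-m\tau)-1}=2i\sum_{k\ge1}\sigma_0(k)\,e(k\tau)+O(1/\nu).
\]
We use the following facts about Estermann's function $\mathcal E(s,p/q):=\sum_k\sigma_0(k)e(kp/q)k^{-s}$; see \cite{Es} and \cite[Lemma~1.1]{Ju}. It is meromorphic, with polynomial growth in vertical strips. Its only pole is at $s=1$, with the same principal part as $q^{1-2s}\zeta(s)^2$. It satisfies $\mathcal E(0,p/q)=O(q\log2q)$ and, if $p\bar p\equiv1\bmod q$,
\[
\mathcal E(s,p/q)=2(2\pi)^{2s-2}\Gamma(1-s)^2q^{1-2s}\big(\mathcal E(1-s,\bar p/q)-\cos(\pi s)\,\mathcal E(1-s,-\bar p/q)\big).
\]
In this appendix, $\Gamma$ and $\zeta$ denote the functions of Euler and Riemann.

Put $z:=-2\pi i(\tau-p/q)$, so that $q|z|=2\pi\nu$. Then
\[
\sum_k\sigma_0(k)\,e(k\tau)=\frac1{2\pi i}\int_{\re s=2}\Gamma(s)\,\mathcal E(s,p/q)\,z^{-s}\,ds .
\]
Moving the line to $\re s=-\frac12$ picks up the residues
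\[
\frac{\gamma-\log(q^2z)}{qz}+O(q\log2q),
\]
where $\gamma$ is Euler's constant. By the functional equation and the reflection formula, the remaining integral is bounded by
\[
O(1/\nu)\sum_k\sigma_0(k)\bigg(\bigg|\int\frac{\Gamma(1-s)}{\sin\pi s}\,w_k^{s-1}\,ds\bigg|+\bigg|\int\Gamma(1-s)\cot(\pi s)\,w_k^{s-1}\,ds\bigg|\bigg),
\]
where $w_k:=4\pi^2k/(q^2z)$. Note that $\re w_k=2\pi ky/\nu^2\ge\pi k$.

By Stirling's formula, the first integral is $O(|w_k|^{-3/2})$, uniformly in $|\arg w_k|<\pi/2$. In the second integral, subtract from $\cot\pi s$ its limit $\pm i$ at that end of the line towards which $|w_k^s|$ grows. The subtracted constant contributes $O(|e^{-w_k}|)$, and the rest is again $O(|w_k|^{-3/2})$. The sum over $k$ is therefore $O(1)$, and the lemma follows.\qed

\end{document}
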